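\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{enumitem,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\first}{\operatorname{first}}
\newcommand{\Path}{\operatorname{path}}
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\title{Sorting $X+Y$ with Real Inputs in $o(n^2\log n)$ Time}
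\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that sorts the $n^2$ pairwise sums of two lists of $n$ real numbers in $O(n^2\log n/\log\log n)$ expected time. The reals are only added, subtracted and compared, and all other work is done on words of $O(\log n)$ bits. To our knowledge, this is the first asymptotic improvement on the $O(n^2\log n)$ time of general-purpose sorting. Whether such an improvement exists has been open since the 1970s. We do not reach the lower bound of order $n^2$.
\end{abstract}

\section{Introduction}
Let $X=(x_1,\ldots,x_n)$ and $Y=(y_1,\ldots,y_n)$ be lists of real numbers. To \emph{sort $X+Y$} is to list the $n^2$ pairs $(i,j)$ in nondecreasing order of $x_i+y_j$. Mergesort does this in $O(n^2\log n)$ time. The problem was studied by Harper, Payne, Savage and Straus~\cite{HPSS} and by Fredman~\cite{Fredman}, who attributes it to Berlekamp. Fredman proved that $O(n^2)$ comparisons suffice. Later work made those comparisons explicit~\cite{Lambert,SS} and reduced the number of linear queries to $O(n\log^2n)$~\cite{KLM}, but did not lower the order of the running time. The time needed to sort $X+Y$ is Problem~41 of the Open Problems Project~\cite{TOPP}.

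We work in the comparison-addition model. Real registers hold the inputs and the constants $0$ and $1$. Their contents can be copied, added, subtracted and compared at unit cost, and cannot be multiplied or rounded. Integers are handled by a standard word RAM with $O(\log n)$-bit words and random bits. Longer integers occupy several words, and all work on them is charged. Logarithms are base two, and $\Ot$ hides a fixed power of $\log n$.

We start from the packed shortest-path engine of Grishin and Zabokritskiy~\cite{GZ}. That engine compares the real lengths of short walks once, before any search. Its many searches then choose their next candidate by looking up bit masks in small tables. We divide the work in the same way. A preparation reads the reals and stores a few packed words for each input number and each range of scales. The $n^2$ searches then run on those words. In~\cite{GZ} it is enough to prepare ranks. The rank of $x_i+y_j$ is not determined by the ranks of $x_i$ and $y_j$, so we must prepare data that can be \emph{added}. Most of this paper shows how to obtain such data from arbitrary reals in $O(n^2)$ time.

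\begin{theorem}\label{thm:main}
There is a randomized algorithm in the comparison-addition model that sorts $X+Y$ for any two lists of $n$ real numbers in expected time
\begin{equation}\label{eq:main}
 O\!\left(\frac{n^2\log n}{\log\log n}\right).
\end{equation}
The expectation is over the random bits of the algorithm. The output is always correct, and equal inputs and equal sums are allowed.
\end{theorem}

The gain is asymptotic only. Our parameters are large powers of $\log n$, and we have not tried to optimize them.

\begin{corollary}\label{cor:main}
Each of the following tasks can be done in expected time \eqref{eq:main}: sorting the pairwise distances of $n$ points on a line, sorting the sums of all contiguous segments of a list of $n$ reals, and deciding whether the $n^2$ sums in $X+Y$ are distinct.
\end{corollary}

Section~\ref{sec:algorithm} states the algorithm. Section~\ref{sec:forest} expresses the input through $\Ot(\sqrt n)$ of its numbers and a forest of errors. Section~\ref{sec:splitters} samples the splitters, and Section~\ref{sec:integer} builds an integer instance that orders them correctly. Section~\ref{sec:packed} gives the packed search, and Section~\ref{sec:time} adds up the costs. Sections~\ref{sec:comparison} and~\ref{sec:conclusion} discuss earlier bounds and the remaining questions. The arithmetic routines are in Appendix~\ref{app:arith}.

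\section{The sorting algorithm}\label{sec:algorithm}
Algorithm~\ref{alg:main} is a sample sort. It draws a $1/\operatorname{polylog}n$ fraction of the sums as splitters and sorts them directly. Once every other sum has been placed between two consecutive splitters, the resulting buckets can be sorted in $O(n^2\log\log n)$ time. Placement is the expensive step, since binary search takes $\Theta(\log n)$ comparisons per sum.

For integer inputs, placement can be faster even when the integers are very long. Up to a carry, the leading part of a sum is the sum of the leading parts. One word can therefore hold short additive fingerprints of an input number at several cut positions. A single table lookup tests a sum against several splitters at all of these positions, and does the work of $\Omega(\log\log n)$ steps of binary search.

We have no access to the digits of a real number, and two sums may agree to arbitrarily many digits. We therefore construct an integer instance that orders almost every sum correctly against the splitters. The construction solves a linear system exactly, which would be too slow with $2n$ unknowns. The main combinatorial step, Proposition~\ref{prop:forest}, leaves only $\Ot(\sqrt n)$ unknowns. The other degrees of freedom lie on the edges of a forest, where they can be rounded one at a time.

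\subsection{Conventions and output}\label{subsec:conventions}
We repeat input numbers until $n$ is a power of four, and omit the extra pairs from the output. To make the sums distinct, replace $x_i$ by $(x_i,in)$ and $y_j$ by $(y_j,j)$, stored as pairs of reals and compared lexicographically. The algorithm makes a bounded number of steps, so only finitely many comparisons can occur on a given input. The pairs thus behave as the reals $x_i+in\xi$ and $y_j+j\xi$ for a sufficiently small $\xi>0$. From now on the inputs are real, all sums are distinct, and $n$ exceeds an absolute constant.

The $2n$ input positions form the set $V$ of \emph{entries}, and entry $p$ has value $v_p$. A \emph{sum} is a pair $e=\{a,b\}$ with one entry from each list, and its value is $v(e)\coloneqq v_a+v_b$. Put $\gap(e,f)\coloneqq|v(e)-v(f)|$. The \emph{rank distance} of two sums is the difference of their positions in the sorted order. The following parameters are fixed throughout.

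\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol&Value&Role\\
\midrule
$N$&$n^2$&number of sums\\
$\kappa$&least power of two at least $\log^3n$&controls the number of exceptions\\
$R$, $K$&$\kappa^{15}$, $N/R$&sampling ratio, number of splitters\\
$h$, $\pi$&$\kappa\sqrt n$, $\kappa^3/\sqrt n$&size of a large component, seed rate\\
$\tau$&$10\log n$&bits of working precision\\
$k$, $\beta$&$\lceil\log^{1/4}n\rceil$, $\lceil3\log\log n\rceil$&search branching, fingerprint bits\\
\bottomrule
\end{tabular}
\end{center}

\begin{algorithm}[t]
\caption{Sorting $X+Y$ with a packed search}\label{alg:main}
\begin{algorithmic}[1]
\Require Lists $X,Y$ of $n$ reals, normalized as in Section~\ref{subsec:conventions}
\Ensure All sums in increasing order
\Statex \textbf{Prepare} (if this phase fails or reaches $N\log n$ steps, use mergesort instead)
\State Choose the seeds and build the error forest \Comment{Section~\ref{sec:forest}}
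\State Draw and sort the splitters $Z$, and find the retained set $Z^*$ \Comment{Section~\ref{sec:splitters}}
\State Form the integer instance, its levels and its residue tables \Comment{Section~\ref{sec:integer}}
\State Build the search states, packed words and lookup table \Comment{Section~\ref{sec:packed}}
\Statex \textbf{Place the sums}
\For{each sum $e\notin Z^*$}
  \State Run the packed search, which points to a sorted sublist of $Z^*$ or gives up\label{line:search}
  \State Find the two neighbors of $e$ in this sublist by binary search\label{line:hint}
  \State Test whether $e$ lies in a bucket adjacent to one of these neighbors\label{line:test}
  \If{no bucket was found}
    \State Find the bucket of $e$ by binary search in $Z^*$\label{line:slow}
  \EndIf
\EndFor
\Statex \textbf{Produce the output}
\State Sort each bucket by mergesort\label{line:buckets}
\State \Return the buckets in order, separated by the members of $Z^*$
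\end{algorithmic}
\end{algorithm}

A \emph{bucket} is one of the open intervals into which the values of $Z^*$ cut the line. Lines~\ref{line:hint}--\ref{line:buckets} compare the true values. The output is therefore correct whatever the preparation and the packed search return. The rest of the paper concerns only the running time.

\section{Seeds and the error forest}\label{sec:forest}
We write each input number as an integer combination of a few input numbers plus a sum of errors. The errors need not be small. What matters is that the large errors cancel in the difference of two nearby sums.

An \emph{error forest} consists of a rooted forest on $V$, a vector $s\in\mathbb R^m$ of values of $m$ distinct entries, called \emph{seeds}, a vector $\ell_p\in\mathbb Z^m$ for each entry $p$, and a real \emph{error} $\eps_p$ for each nonroot $p$. We require
\begin{equation}\label{eq:rep}
 v_p=\langle\ell_p,s\rangle+\sum_{q\in\Path(p)}\eps_q,
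\end{equation}
where $\Path(p)$ lists the nonroot vertices on the way from $p$ to its root, starting with $p$. At a root, $\ell_p$ is a unit vector. Elsewhere it differs from the vector of the parent by zero or by a difference of two unit vectors. Thus $\|\ell_p\|_1\leq4n$. For $e=\{a,b\}$ put $\ell(e)\coloneqq\ell_a+\ell_b$, and call $g(e)\coloneqq\langle\ell(e),s\rangle$ the \emph{seed part} of $e$. For any two sums, \eqref{eq:rep} gives
\begin{equation}\label{eq:diff}
 v(e)-v(f)=g(e)-g(f)+\sum_qd_q\eps_q,\qquad d_q\in\{-2,\ldots,2\},
\end{equation}
where $d_q$ counts the occurrences of $q$ on the two paths of $e$, minus those on the two paths of $f$.

For $\delta\geq0$, let $\first_\delta(p)$ be the first $q\in\Path(p)$ with $|\eps_q|>\delta$, or $\bot$ if there is none. Two sums $\{a,b\}$ and $\{a',b'\}$ \emph{agree at $\delta$} if
\[
 \{\first_\delta(a),\first_\delta(b)\}=\{\first_\delta(a'),\first_\delta(b')\}
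\]
as multisets. This is an equivalence relation. The vertex $\first_\delta(p)$ determines all vertices of $\Path(p)$ whose errors exceed $\delta$ in absolute value. Hence agreement at $\delta$ implies agreement at every larger threshold, and it implies
\begin{equation}\label{eq:cancel}
 d_q=0\quad\text{whenever }|\eps_q|>\delta.
\end{equation}
A \emph{$D$-pair} is an unordered pair of distinct sums at rank distance at most $D$. There are at most $ND$ of them, and each sum belongs to at most $2D$.

\begin{proposition}\label{prop:forest}
In expected time $O(N)$ one can construct a random error forest with the following properties.
\begin{enumerate}
\item With probability $1-O(1/n)$, it has $m=O(\kappa^6\sqrt n)$ seeds.
\item For each $D\geq R$, the expected number of $D$-pairs $\{e,f\}$ that do not agree at $\gap(e,f)$ is at most $3ND/\kappa$.
\end{enumerate}
\end{proposition}

\subsection{Random links}
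Sort the entries by value. Join each two consecutive entries by a \emph{link}, whose error is the difference of their values. Then perform $\kappa^3$ independent rounds.

In a round, form two independent sets $B,B'\subseteq V$, each containing every entry independently with probability $\pi$. Give every entry $q$ and every pair $(r,r')\in B\times B'$ an independent uniform color from $\{1,\ldots,R\}$. The triple $(q,r,r')$ is \emph{selected} if $r\in B$, $r'\in B'$, and $q$ has the same color as $(r,r')$. For a selected triple, put $t\coloneqq v_q+v_{r'}-v_r$. Link $q$ to the last entry of value below $t$ and to the first entry of value at least $t$, when these exist. Such a link from $q$ to $p$ has label $(r,r')$ and error
\begin{equation}\label{eq:link}
 v_p-t=v_p+v_r-v_q-v_{r'}.
\end{equation}

Let $G_\delta$ be the graph on $V$ formed by the links created so far whose errors are at most $\delta$ in absolute value. If $(q,r,r')$ is selected, then for \emph{every} entry $p$,
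\begin{equation}\label{eq:connect}
 p\text{ and }q\text{ are connected in }G_\delta\text{ for }\delta=|v_p+v_r-v_q-v_{r'}|.
\end{equation}
Indeed, $q$ is linked to the entry nearest to $t$ on the side of $p$. Links between consecutive entries lead from there to $p$. None of these errors exceeds $|v_p-t|$.

\subsection{Matching the entries of nearby sums}
A component of $G_\delta$ is \emph{large} if it has at least $h$ entries, and \emph{small} otherwise. Let $\size_\delta(p)$ be the minimum of $h$ and the size of the component of $p$. The \emph{home} of $p$ is its component if that is small. All entries in large components share one further home. A pair $\{e,f\}$ is \emph{matched} if, at threshold $\gap(e,f)$, the entries of $e$ and the entries of $f$ have the same multiset of homes. New links only merge homes, so a matched pair stays matched.

\begin{lemma}\label{lem:matched}
For each $D\geq R$, the expected number of unmatched $D$-pairs after the last round is at most $3ND/\kappa$.
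\end{lemma}
\begin{proof}
\emph{Discarding concentrated pairs.} Fix an entry $p$. There are at most $2nD$ ordered pairs $(e,f)$ such that $p\in e$ and $\{e,f\}$ is a $D$-pair. Call an entry \emph{frequent for $p$} if it belongs to $f$ in more than $2Dh$ of them. Each input list has at most $n/h$ such entries. Hence at most $(n/h)^2=n/\kappa^2$ sums consist of two entries frequent for $p$.

Discard a $D$-pair if both entries of one of its sums are frequent for one and the same entry of the other sum. This removes at most $2n\cdot(n/\kappa^2)\cdot2D\leq ND/\kappa$ pairs, and does not depend on the links. Call a $D$-pair \emph{open} if it is unmatched and has not been discarded.

\emph{A useful link for each open pair.} Fix the links present at the start of a round. We claim that an open pair with gap $\delta$ can be written as $\{\{p,r\},\{q,r'\}\}$ so that, in $G_\delta$,
\begin{enumerate}[label=(\roman*)]
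\item the component of $p$ is small and does not contain $q$, and $\size_\delta(q)\geq\size_\delta(p)$;
\item either $r'$ is not frequent for $p$, or $r$ and $r'$ lie in the same small component.
\end{enumerate}
Among the four entries of the pair, take one of least size. Its component is small, since otherwise the pair would be matched. Suppose that this component contains neither entry of the opposite sum. Take the chosen entry as $p$. As the pair was not discarded, one entry of the opposite sum is not frequent for $p$, and we take it as $r'$. Then (i) and (ii) hold.

Otherwise this small component contains one entry of each sum, and we use these two as $r$ and $r'$. The remaining two entries have different homes, since the pair is unmatched. Take the one of smaller size as $p$ and the other as $q$. They are not both in large components, so (i) and (ii) hold again.

Fix one such representation for every open pair. Among the open pairs with a given $p$, at most $2D$ have a given $r$. At most $4Dh$ have a given $r'$. Indeed, the first alternative in (ii) accounts for at most $2Dh$ by the definition of frequency. In the second alternative, $r$ belongs to the largest small component that contains $r'$ at any threshold, because these components are nested. There are fewer than $h$ such $r$, and each accounts for at most $2D$ pairs.

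\emph{The chance of finding such a link.} Let $Q$ be a set of $w\geq nD/\kappa^2$ open pairs with the same $p$. Their triples $(q,r,r')$ are distinct. Let $S$ count those selected in the round, so $\Ex S=w\pi^2/R$. For the analysis, give colors to all pairs in $V\times V$. The color conditions of two distinct triples are independent, because each involves a color that the other does not. Separating the cases in which two triples share $r$, $r'$ or both gives
\[
 \Ex S^2\leq\Ex S+(\Ex S)^2\left(1+\frac{2D+4Dh}{w\pi}+\frac{2D}{w\pi^2}\right).
\]
Our parameters satisfy $w\pi\geq Dh$ and $w\pi^2\geq D\geq R$. Thus $\Ex S\geq1$ and $\Ex S^2\leq10(\Ex S)^2$. By the Cauchy--Schwarz inequality, $\Pr[S>0]\geq1/10$.

\emph{Progress.} Define
\[
 \Phi\coloneqq\sum_{D\text{-pairs }\{e,f\}}\ \sum_{p}\bigl\lfloor\log\size_{\gap(e,f)}(p)\bigr\rfloor,
\]
where the inner sum runs over the four entries of the pair, with multiplicity. This potential never decreases and lies in $[0,4ND\log n]$.

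Suppose a round starts with at least $ND/\kappa$ open pairs. Group them by $p$ and by $j=\lfloor\log\size_\delta(p)\rfloor$, where $\delta$ is the gap of the pair. There are at most $2n\log n$ groups. Those with fewer than $2nD/\kappa^2$ members contain at most $4ND\log n/\kappa^2\leq ND/(2\kappa)$ pairs in total.

In each other group, let $Q$ be the half with the smallest gaps, rounded up. With probability at least $1/10$, the triple of some pair in $Q$ is selected. Let $\delta$ be the gap of that pair. By \eqref{eq:connect} and (i), two components of $G_\delta$ with at least $2^j$ entries each are joined, and one contains $p$. Also $2^{j+1}\leq h$, since $h$ is a power of two. Hence $p$ now has size at least $2^{j+1}$ at every threshold at least $\delta$. At least half of the group has such a gap, and each of those pairs adds at least one to $\Phi$. The expected increase of $\Phi$ in the round is therefore at least $ND/(40\kappa)$.

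If at least $ND/\kappa$ pairs are open at the end, then the same was true at the start of all $\kappa^3$ rounds. The probability $\theta$ of this event thus satisfies $\theta\kappa^3ND/(40\kappa)\leq4ND\log n$, which gives $\theta\leq1/\kappa$. The expected number of open pairs is at most $ND/\kappa+\theta ND\leq2ND/\kappa$. Adding the discarded pairs proves the lemma.
\end{proof}

\subsection{From links to a forest}
\begin{proof}[Proof of Proposition~\ref{prop:forest}]
Process the links by increasing absolute error, as in Kruskal's algorithm. Add a link when it joins two different trees, unless both have at least $h$ entries. When two small trees join to form a large one, choose any of its entries as the root. The links connect $V$, so every final tree is large and has exactly one root. There are at most $2n/h$ roots.

The seeds are the roots and the members of all sets $B$ and $B'$. The expected total size of these sets is $4\kappa^6\sqrt n$, and a Chernoff bound gives the first assertion. By \eqref{eq:link}, the value of a child is the value of its parent, plus a difference of two seeds if the link has a label, plus or minus the error of the link. This defines $\ell_p$ and $\eps_p$ satisfying \eqref{eq:rep}. The vectors are stored implicitly through the labels. One pass over the forest computes all reals $\langle\ell_p,s\rangle$.

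After the links of absolute error at most $\delta$ have been processed, the small trees are exactly the small components of $G_\delta$. This holds by induction, since a link between different trees is skipped only if both are large. An entry of a large tree is already joined to its root, so its $\first_\delta$ is $\bot$. The entries of one small tree have the same $\first_\delta$: either that tree contains their final root, or their final root paths leave it by one common edge, which is added later. Thus matched pairs agree at their gap, and Lemma~\ref{lem:matched} gives the second assertion.

The expected number of selected triples is $\kappa^3\cdot2n(2n\pi)^2/R=O(\kappa^9N/R)$. Grouping by color lists them with $\Ot(n)$ additional work. Each costs $O(\log n)$ for binary search, sorting and union operations. The total is $O(N)$.
\end{proof}

\section{Splitters and regular sums}\label{sec:splitters}
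Draw a uniformly random sequence of $K$ distinct sums, independently of the forest. They form the set $Z$ of \emph{splitters}, which we sort by value. We show that almost every sum is well behaved with respect to almost all splitters at once.

\subsection{Anchored sums}
A splitter $z\neq e$ is a \emph{reference} of the sum $e$ if it was drawn before every splitter whose value lies strictly between $v(e)$ and $v(z)$. This is the ancestor rule of randomized search trees~\cite{SA}. The sum $e$ is \emph{anchored} if it agrees with each of its references $z$ at $\gap(e,z)$. The anchored splitters are \emph{retained} and form the set $Z^*$.

\begin{lemma}\label{lem:anchor}
An anchored sum $e$ agrees with every retained splitter $z\neq e$ at $\gap(e,z)$. In expectation, $O(N\log n/\kappa)$ sums and $O(K\log n/\kappa)$ splitters are not anchored. The set $Z^*$ can be found in expected time $O(K\log^2n)$.
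\end{lemma}
\begin{proof}
Let $z'$ be the earliest splitter in the closed interval between $e$ and $z$. It is equal to $e$ or is a reference of $e$, and the same holds for $z$. Both gaps are at most $\gap(e,z)$. Hence $e$ and $z$ both agree with $z'$ at this threshold, and so agree with each other.

Extend the sample to a random order of all sums. A sum at rank distance $t$ from $e$ can be a reference of $e$ only if it is a splitter and precedes the $t-1$ sums between them. This has probability at most $\min\{1/R,1/t\}$, also when we condition on $e$ being a splitter. Group the pairs by the least power of two $D\geq\max\{R,t\}$; the probability is then at most $2/D$. By Proposition~\ref{prop:forest}, the expected number of sums that are not anchored is at most
\[
 \sum_D2\cdot\frac{3ND}{\kappa}\cdot\frac2D=O(N\log n/\kappa).
\]
Requiring $e$ to be a splitter multiplies this bound by $1/R$.

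Store for each splitter its nearest earlier-drawn splitter on each side. Following these pointers from the two neighbors of a splitter lists its references, of which there are $O(\log n)$ in expectation. Ancestor jump pointers that store the largest absolute error skipped evaluate $\first_\delta$ in $O(\log n)$ time.
\end{proof}

\subsection{A basis for the seed parts}\label{subsec:basis}
Sort the splitters a second time, by seed part. For consecutive $z,z'$ in this order, call $\ell(z')-\ell(z)$ a \emph{step} and $g(z')-g(z)\geq0$ its \emph{length}. Scan the steps by increasing length, and keep each one that is linearly independent of those already kept. Let $F_1,\ldots,F_\nu$ be the kept steps and $f_1,\ldots,f_\nu$ their lengths. Here $\nu\leq m$. When $m=\Ot(\sqrt n)$, Appendix~\ref{app:basis} finds them in $O(N)$ time with probability $1-O(1/n)$.

A sum $e$ is \emph{spanned} if, for every splitter $z$,
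\begin{equation}\label{eq:spanned}
 \ell(e)-\ell(z)\in\operatorname{span}\{F_i:f_i\leq|g(e)-g(z)|\}.
\end{equation}
The next proof is the backward analysis familiar from random sampling for linear programs and spanning forests~\cite{Clarkson,KKT}.

\begin{lemma}\label{lem:spanned}
Every splitter is spanned. The expected number of sums that are not spanned is at most $4nR$.
\end{lemma}
\begin{proof}
For a set $S$ of sums, let $U_S(\delta)$ be the span of all $\ell(e)-\ell(f)$ with $e,f\in S$ and $|g(e)-g(f)|\leq\delta$. Up to sign, each such vector is a sum of steps of $S$ of length at most $\delta$. Hence the steps of length at most $\delta$ that the scan keeps for $S$ span $U_S(\delta)$. Taking $S=Z$ proves the first assertion.

Fix the forest, choose $e\notin Z$ uniformly, and put $S=Z\cup\{e\}$. Given $S$, the sum $e$ is uniform in $S$. Under a fixed tie rule, the steps kept for $S$ involve at most $2m$ sums. If $e$ is not among them, then $U_S(\delta)=U_Z(\delta)$ for all $\delta$, and $e$ is spanned. The expected number of exceptions is at most $2mN/(K+1)\leq4nR$.
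\end{proof}

Call a sum \emph{regular} if it is anchored and spanned. Every retained splitter is regular.

We also need the magnitudes at which steps occur. The first \emph{mark} is the least positive step length. Each later mark is the least step length that is at least twice the preceding mark. Thus every positive step length lies in $[\gamma,2\gamma)$ for some mark $\gamma$. The following count uses the subset-sum pigeonhole argument that also underlies~\cite{KLM}.

\begin{lemma}\label{lem:marks}
There are $O(m\log n)$ marks.
\end{lemma}
\begin{proof}
Each mark exceeds the sum of the earlier ones, so different sets of marks have different sums. Choose a step for each mark. Length is a linear function of the step, so different sets of these steps have different vector sums. All those vectors lie in $\{-16nK,\ldots,16nK\}^m$. With $t$ marks we obtain $2^t\leq(32nK+1)^m$.
\end{proof}

\section{The integer instance}\label{sec:integer}
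In this section and the next, assume that $m=O(\kappa^6\sqrt n)$ and that the kept steps were computed correctly. We replace the errors and the lengths $f_i$ by integers, shrinking only the very large ratios between them.

\subsection{Rounding without cancellation}
\begin{lemma}\label{lem:round}
Let $u_1,\ldots,u_t$ be reals and let $W>t$, with $t$ and $\log W$ polynomial in $n$. In $\Ot(t\log W)$ time one can compute integers $\tilde u_1,\ldots,\tilde u_t$ with the following property. For every $c\in\mathbb Z^t$ such that
\begin{equation}\label{eq:nocancel}
 \|c\|_1\leq W\qquad\text{and}\qquad|u_i|\leq W\,|\langle c,u\rangle|\quad\text{whenever }c_i\neq0,
\end{equation}
the numbers $\langle c,u\rangle$ and $\langle c,\tilde u\rangle$ have the same sign, possibly zero. Each $\tilde u_i$ is stored as an $O(\log W)$-bit integer times $2^{j}$, where $0\leq j=O(t\log W)$.
\end{lemma}
The proof is in Appendix~\ref{app:round}. Frank and Tardos~\cite{FT} preserve signs without the second condition in \eqref{eq:nocancel}, using lattice reduction. The preceding sections supply that condition and allow this much cheaper rounding.

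Complete $F_1,\ldots,F_\nu$ by unit vectors to the rows of a nonsingular $m\times m$ matrix $F$. Put
\[
 \Delta\coloneqq|\det F|,\qquad H\coloneqq(16n)^m,\qquad W\coloneqq32nH.
\]
Apply Lemma~\ref{lem:round} to one list containing the lengths $f_i$, the errors $\eps_q$ and the marks $\gamma$. The list has $O(n)$ members, so this takes $\Ot(n^{3/2})$ time. Multiply all results by $2^{2\tau}$, and denote them by $\tilde f_i$, $\tilde\eps_q$ and $\tilde\gamma$. Define the integers
\begin{equation}\label{eq:model}
 \tilde s\coloneqq\Delta F^{-1}(\tilde f_1,\ldots,\tilde f_\nu,0,\ldots,0)^{\mathsf T},\qquad
 \tilde v_p\coloneqq\langle\ell_p,\tilde s\rangle+\Delta\sum_{q\in\Path(p)}\tilde\eps_q.
\end{equation}
For $e=\{a,b\}$ put $\tilde v(e)\coloneqq\tilde v_a+\tilde v_b$ and $\tilde g(e)\coloneqq\langle\ell(e),\tilde s\rangle$. These numbers have $\Ot(n^{3/2})$ bits and are never written out.

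\begin{proposition}\label{prop:order}
Let $e$ be regular and let $z\neq e$ be a retained splitter.
\begin{enumerate}
\item The differences $\tilde v(e)-\tilde v(z)$ and $v(e)-v(z)$ have the same sign.
\item If $d_q\neq0$ in \eqref{eq:diff} for $e$ and $z$, then $\Delta|\tilde\eps_q|<2|\tilde v(e)-\tilde v(z)|$.
\item For any two splitters $z',z''$, either $\tilde g(z')=\tilde g(z'')$ or some mark $\gamma$ satisfies
\[
 \Delta\tilde\gamma/2<|\tilde g(z')-\tilde g(z'')|<4K\Delta\tilde\gamma.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The rows of $F$ and the vector $\ell(e)-\ell(z)$ have $1$-norm at most $16n$. By Cramer's rule and Hadamard's inequality, $1\leq\Delta\leq H$ and $\Delta(\ell(e)-\ell(z))=\sum_ic_iF_i$ with integers $|c_i|\leq H$. By \eqref{eq:spanned}, $c_i\neq0$ only if $i\leq\nu$ and $f_i\leq|g(e)-g(z)|$. Equations \eqref{eq:diff} and \eqref{eq:model} give
\begin{equation}\label{eq:both}
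 \begin{aligned}
 \Delta\bigl(v(e)-v(z)\bigr)&=\sum_ic_if_i+\sum_q\Delta d_q\eps_q,\\
 \tilde v(e)-\tilde v(z)&=\sum_ic_i\tilde f_i+\sum_q\Delta d_q\tilde\eps_q.
 \end{aligned}
\end{equation}
The common coefficient vector has $1$-norm at most $6nH$. Put $\delta\coloneqq\gap(e,z)$. By Lemma~\ref{lem:anchor} and \eqref{eq:cancel}, every error that occurs has absolute value at most $\delta$. Hence $|g(e)-g(z)|\leq(4n+1)\delta$, and the same bound holds for every $f_i$ that occurs. The first line of \eqref{eq:both} has absolute value $\Delta\delta\geq\delta$. Thus \eqref{eq:nocancel} holds, and item~1 follows.

For item~2, apply Lemma~\ref{lem:round} to the combination $2\Delta|v(e)-v(z)|-\Delta|\eps_q|$, whose value is at least $\Delta\delta$. Here $\tilde\eps_q$ has the sign of $\eps_q$, by the same lemma for a unit vector.

For item~3, consider a step of length $t$, and let $\tilde t$ be the corresponding difference of $\tilde g$. As above, $\Delta t=\sum c_if_i$ and $\tilde t=\sum c_i\tilde f_i$, and only lengths $f_i\leq t$ occur. If $t=0$, then $\tilde t=0$. Otherwise let $\gamma\leq t<2\gamma$. Both $2\Delta t-\Delta\gamma$ and $4\Delta\gamma-\Delta t$ are at least $\gamma$, and they involve only list members below $2\gamma$. Lemma~\ref{lem:round} gives $\Delta\tilde\gamma/2<\tilde t<4\Delta\tilde\gamma$. Finally, $|\tilde g(z')-\tilde g(z'')|$ is a sum of fewer than $K$ of these nonnegative numbers $\tilde t$. If it is not zero, take the mark of the largest one.
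\end{proof}

\subsection{Levels and cells}
We can afford tables for only $n/\operatorname{polylog}n$ bit positions. Call $\lfloor\log(\Delta|\tilde u|)\rfloor$ the \emph{position} of a nonzero list member $u$. The \emph{special positions} are those of all marks and of every $R$th nonzero error, taken in increasing order of $|\tilde\eps_q|$.

Collect the integer $\tau$ and all integers within distance $\tau$ of a special position. Add an integer $\lambda_*=\Ot(n^{3/2})$ that exceeds these by at least two and satisfies $|\tilde v(e)|<2^{\lambda_*-3}$ for all $e$. List the collection in order as
\[
 \tau=\lambda_0\leq\lambda_1\leq\cdots\leq\lambda_L=\lambda_*,
\]
repeating only $\lambda_*$, and just often enough to make $L$ a power of $k$. By Lemma~\ref{lem:marks},
\begin{equation}\label{eq:L}
 L=O\bigl(k\tau(m\log n+n/R)\bigr)=O(\kappa n/R).
\end{equation}
Choose a uniform integer $\zeta\in[2^{\lambda_*-2},2^{\lambda_*-1})$, and put
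\[
 \cell_i(e)\coloneqq\bigl\lfloor(\tilde v(e)+\zeta)/2^{\lambda_i}\bigr\rfloor.
\]
A \emph{cell at level $i$} is an interval of values of $\tilde v$ on which this number is constant. Each cell lies inside one cell at every higher level, and one cell at level $L$ contains all sums. A cell is \emph{occupied} if it contains a retained splitter. All values $\tilde v(e)$ are multiples of $2^{\lambda_0}$, so different values lie in different cells at level zero.

Consecutive levels may be many bits apart. The next lemma shows that little happens between them.

\begin{lemma}\label{lem:children}
A cell at level $i\geq1$ contains at most $2R^2$ occupied cells at level $i-1$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_{i-1}$ and $\lambda'=\lambda_i$. We may assume $\lambda'\geq\lambda+2$. Then every special position is at most $\lambda-\tau$ or at least $\lambda'+\tau$. Call an error \emph{intermediate} if its position lies strictly between these two bounds. The intermediate errors are consecutive in sorted order and none was selected, so there are fewer than $R$ of them.

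The \emph{type} of an entry $p$ is the first vertex of $\Path(p)$ with an intermediate error, or $\bot$. It determines all intermediate errors on that path. The type of a sum is the pair of types of its entries, so there are at most $R^2$ types of sums.

Let $z,z'$ be distinct retained splitters of the same type in one cell at level $i$. The intermediate errors cancel in their difference. By item~2 of Proposition~\ref{prop:order}, every error that does not cancel has position at most $\lambda'$. If it is nonzero, its position is therefore at most $\lambda-\tau$. In total, the errors contribute at most $4n\cdot2^{\lambda-\tau+1}\leq2^\lambda/4$ to $|\tilde v(z)-\tilde v(z')|$.

It follows that $|\tilde g(z)-\tilde g(z')|<2^{\lambda'+1}$. If this difference is nonzero, the mark in item~3 has position below $\lambda'+2$, and hence at most $\lambda-\tau$. The difference is then below $4K\cdot2^{\lambda-\tau+1}\leq2^\lambda/4$. Thus $|\tilde v(z)-\tilde v(z')|<2^\lambda$. Each type occupies at most two cells at level $i-1$ inside the given cell.
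\end{proof}

We identify cells by residues modulo a random prime, as in~\cite{KR}. The next lemma is proved in Appendix~\ref{app:residue}.

\begin{lemma}\label{lem:residue}
In expected time $O(N)$ one can compute a prime $P\in[n^{10},2n^{10}]$ and $O(\log n)$-bit fixed-point numbers $\rho_i(p)\in[0,P)$, for all entries $p$ and levels $i$. With probability $1-O(1/n)$, the following hold for all levels $i$ and all sums $e=\{a,b\}$ and $f$.
\begin{enumerate}
\item $\cell_i(e)\equiv\lfloor\rho_i(a)+\rho_i(b)\rfloor\pmod P$.
\item If $\cell_i(e)-\cell_i(f)\equiv j\pmod P$ with $j\in\{-1,0,1\}$, then $\cell_i(e)-\cell_i(f)=j$.
\end{enumerate}
\end{lemma}

\section{The packed search}\label{sec:packed}
Assume the conclusions of Lemma~\ref{lem:residue}. We can then identify the cell of a sum at any one level in constant time. To examine several levels together, we drop the carry and use the \emph{rough residue}
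\begin{equation}\label{eq:rough}
 \hat c_i(e)\coloneqq\bigl(\lfloor\rho_i(a)\rfloor+\lfloor\rho_i(b)\rfloor\bigr)\bmod P,
\end{equation}
which is congruent to $\cell_i(e)$ or to $\cell_i(e)-1$. The search adapts the predecessor scheme of Beame and Fich~\cite{BF}: each move shrinks either the number of candidates or the range of levels by a factor $k$.

\begin{proposition}\label{prop:search}
After $O(N)$ expected preparation time, a search for a sum takes $O(\log n/\log\log n)$ time. For each regular sum $e\notin Z^*$, with probability $1-O(1/\log n)$ it returns a pointer to a sorted list of at most $4R^2$ retained splitters that includes the predecessor or the successor of $e$ in $Z^*$.
\end{proposition}
Fix a regular sum $e\notin Z^*$. By Proposition~\ref{prop:order}, the values $v$ and $\tilde v$ order $Z^*\cup\{e\}$ in the same way. In particular, the cell of $e$ at level zero is unoccupied.

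\subsection{States and moves}
A \emph{window} is an interval of levels $I=[tk^j,(t+1)k^j]\subseteq[0,L]$, for integers $t,j\geq0$. If $j\geq1$, it divides into $k$ shorter windows, whose $k+1$ endpoints are the \emph{grid levels} of $I$. The grid levels of a window of length one are its endpoints. The \emph{weight} $\mu_I(C)$ of a cell $C$ is the number of occupied cells inside $C$ at the bottom level of $I$.

A \emph{state} is a pair $(C,I)$, where $C$ is an occupied cell at a grid level of $I$. The search maintains the invariant
\begin{equation}\label{eq:invariant}
 e\text{ lies in }C,\text{ and the cell of }e\text{ at the bottom level of }I\text{ is unoccupied}.
\end{equation}
It starts with the cell at level $L$ and the window $[0,L]$.

A state is \emph{terminal} if $\mu_I(C)=1$ or $I$ has length one. It stores the first and last retained splitter of each occupied bottom-level cell in $C$. By Lemma~\ref{lem:children}, this list has at most $4R^2$ members. Since $C$ is an interval containing $e$ and a retained splitter, it contains the predecessor or the successor of $e$. By \eqref{eq:invariant}, that splitter is first or last in its bottom-level cell. The search returns the list.

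In a nonterminal state, consider the occupied cells inside $C$ at the grid levels up to that of $C$. Such a cell is \emph{heavy} if its weight exceeds $\mu_I(C)/k$, and \emph{light} otherwise. There are fewer than $k$ heavy cells at each grid level, and $C$ is heavy. Every light cell lies in a unique \emph{maximal} light cell, one whose cell at the next grid level above is heavy.

The \emph{targets} at a grid level are the residues of $c$ and $c-1$ modulo $P$, for the numbers $c$ of its heavy cells. Let $i$ be the lowest grid level at which $\hat c_i(e)$ is a target. It exists because $e$ lies in $C$. By \eqref{eq:rough}, the sum $e$ lies in no heavy cell below level $i$. By Lemma~\ref{lem:residue}, its cell $C'$ at level $i$ is heavy or adjacent to a heavy cell. The search acts as follows.
\begin{enumerate}
\item If $C'$ is unoccupied, return the first and last retained splitters of an adjacent heavy cell. One of them is the predecessor or the successor of $e$.
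\item If $C'$ is light, move to $(C'',I)$, where $C''$ is the maximal light cell containing $C'$.
\item If $C'$ is heavy, then $i$ is not the bottom level, by \eqref{eq:invariant}. Let $i^-$ be the next lower grid level and $C''$ the cell of $e$ there. If $C''$ is occupied, it is a maximal light cell, and the search moves to $(C'',I)$. Otherwise it moves to $(C',[i^-,i])$.
\end{enumerate}
Each move preserves \eqref{eq:invariant}. A move to a light cell divides the weight by at least $k$. The other move divides the length of the window by $k$ and does not increase the weight. The number of moves is therefore at most
\begin{equation}\label{eq:depth}
 \log_kK+\log_kL=O(\log n/\log\log n).
\end{equation}

\subsection{Preparing the states}
The children of a nonterminal state are the states $(C'',I)$ for its maximal light cells and the states $(C',[i^-,i])$ for its heavy cells above the bottom level. We build the whole tree of states in advance. Its depth is bounded by \eqref{eq:depth}.

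A \emph{boundary} of $(C,I)$ is a pair of consecutive retained splitters that lie in $C$ but in different bottom-level cells. A state of weight $\mu$ has $\mu-1$ boundaries. Every boundary of a child is a boundary of its parent. Conversely, consider the lowest cell at a grid level that contains both splitters of a boundary of the parent. If this cell is light, the boundary belongs only to the child for its maximal light cell. If it is heavy, the boundary belongs only to the child for that heavy cell. Thus the states at one depth have disjoint sets of boundaries. The nonterminal states at one depth have $\mu\geq2$, so there are at most $K$ of them, with total weight at most $2K$.

Each state receives from its parent the sorted list of its occupied bottom-level cells, given by their first and last splitters. From this list and Lemma~\ref{lem:residue}, a nonterminal state computes its cells at all grid levels, their weights and the lists for its children in $O(k\mu+k^2)$ time. It stores these cells in a static dictionary~\cite{FKS}, keyed by level and residue, together with their status, end splitters and child pointers. The dictionary takes expected linear time to build and constant time to query. The whole tree takes $O(Kk^2\log n)=O(N)$ expected time. Once the level $i$ is known, a move costs a constant number of dictionary queries.

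\subsection{Finding the level by one lookup}
Choose $A$ uniformly from $\{0,\ldots,P-1\}$, and define the $\beta$-bit fingerprint
\[
 \varphi(c)\coloneqq\bigl\lfloor2^\beta\,(Ac\bmod P)/P\bigr\rfloor.
\]
Almost additive hash functions of this kind were used for integer 3SUM in~\cite{BDP}. Directly from the definition,
\begin{equation}\label{eq:additive}
 \bigl(\varphi(c+c')-\varphi(c)-\varphi(c')\bigr)\bmod2^\beta\in\{0,1\}.
\end{equation}
For every entry $p$ and every window of length at least $k$, store one word containing $\varphi(\lfloor\rho_i(p)\rfloor)$ for the $k+1$ grid levels $i$. This takes $O(nL)=O(N)$ time. For every nonterminal state, store one word containing the fingerprints of its targets. It has $2k$ slots per grid level, ordered by level, with a flag for each unused slot.

For $e=\{a,b\}$, a target $t$ at level $i$ \emph{passes} if
\[
 \bigl(\varphi(t)-\varphi(\lfloor\rho_i(a)\rfloor)-\varphi(\lfloor\rho_i(b)\rfloor)\bigr)\bmod2^\beta\in\{0,1\}.
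\]
The mask of passing targets is a function of the words of $a$, of $b$ and of the state. Together these have $O(k^2\beta)=o(\log n)$ bits. As in~\cite{ADKF,GZ}, we tabulate the lowest set position of the mask for all possible arguments, in $n^{o(1)}$ time. The search takes the level of that position as $i$. It gives up if the prescribed action is undefined or the number of moves exceeds \eqref{eq:depth}.

\begin{proof}[Proof of Proposition~\ref{prop:search}]
The time bounds were established above. It remains to compare the table lookups with the exact tests $\hat c_i(e)=t$. If $\hat c_i(e)=t$, the target passes by \eqref{eq:additive}. If a different target $t$ passes, then $\varphi(t)$ and $\varphi(\hat c_i(e))$ differ by at most one modulo $2^\beta$. In that case $A(t-\hat c_i(e))/P$ is within $2^{1-\beta}$ of an integer, which has probability at most $2^{3-\beta}$.

The states visited under exact tests do not depend on $A$, and they have $O(k^2\log n)$ targets in total. The probability that any of them passes wrongly is $O(k^2\log n/2^\beta)=O(1/\log n)$. Otherwise the packed search visits exactly these states and returns the required list.
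\end{proof}

\section{The running time}\label{sec:time}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness was shown in Section~\ref{subsec:conventions}, and every execution takes $O(N\log n)$ time. Events of probability $O(1/\log n)$ therefore add only $O(N)$ to the expected time.

We may thus assume that $m=O(\kappa^6\sqrt n)$, that the kept steps are correct, and that the conclusions of Lemma~\ref{lem:residue} hold. By Lemma~\ref{lem:anchor} and Markov's inequality, we may assume that $Z^*$ is nonempty. We may also assume that every $3R\log n$ consecutive sums include a splitter, since a given run of this length is missed with probability at most $(1-3R\log n/N)^K\leq n^{-3}$.

\emph{Preparation.} By Proposition~\ref{prop:forest}, Lemmas~\ref{lem:anchor}, \ref{lem:round} and~\ref{lem:residue}, Appendix~\ref{app:basis} and Proposition~\ref{prop:search}, this phase takes expected time $O(N)$ on the above events. By Markov's inequality, it reaches its limit of $N\log n$ steps with probability $O(1/\log n)$.

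\emph{Placement.} Line~\ref{line:search} costs $O(\log n/\log\log n)$ per sum. When the search succeeds as in Proposition~\ref{prop:search}, one of the two neighbors found in line~\ref{line:hint} is the predecessor or the successor of $e$ in $Z^*$. Lines~\ref{line:hint}--\ref{line:test} then find the bucket in $O(\log R)=O(\log\log n)$ time. By Lemmas~\ref{lem:anchor} and~\ref{lem:spanned} and Proposition~\ref{prop:search}, the expected number of other sums is
\[
 O(N\log n/\kappa+nR+N/\log n)=O(N/\log n).
\]
Each of them costs $O(\log n)$.

\emph{Buckets.} A bucket containing no splitter has fewer than $3R\log n$ sums. Sorting all such buckets takes $O(N\log\log n)$ time. A bucket containing $t\geq1$ splitters, none of which is retained, has $O(tR\log n)$ sums. By Lemma~\ref{lem:anchor}, the expected total size of these buckets is $O(N\log^2n/\kappa)=O(N/\log n)$, so sorting them costs $O(N)$.

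The three phases together take expected time \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For distances, sort $X+Y$ with $Y=-X$ and keep the nonnegative differences. For segment sums, take $X$ to be the list of prefix sums, including the empty one, take $Y=-X$, and keep the pairs with $i>j$. For distinctness, compare the original values of consecutive pairs in the output.
\end{proof}

\section{Comparison with earlier bounds}\label{sec:comparison}
The bound of Fredman~\cite{Fredman} and that of Kane, Lovett and Moran~\cite{KLM} are depths of decision trees. They do not charge for deciding which query to ask or for producing the order. The algorithms of Lambert~\cite{Lambert} and of Steiger and Streinu~\cite{SS} make $O(n^2)$ comparisons, but their running times do not improve on $O(n^2\log n)$. Theorem~\ref{thm:main} charges all work and lowers this time by a factor $\log\log n$. It does not improve the known numbers of comparisons.

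If the inputs are integers that fit in a machine word, general integer sorting~\cite{HT} already gives $O(n^2\sqrt{\log\log n})$ expected time. The real sorting algorithm of Han~\cite{Han} converts reals to integers using multiplication and rounding. Neither applies in the comparison-addition model, where sorting $N$ unrelated reals takes $\Omega(N\log N)$ comparisons. Our saving comes from the additive structure of $X+Y$.

Gr\o nlund and Pettie~\cite{GP} obtain their bounds for real 3SUM by determining the sorted orders of many small blocks of $X+Y$ together. Merging those blocks would still take order $n^2\log n$ time by the usual methods. Alman and Vassilevska Williams~\cite{AVW} recently gave a truly subquadratic algorithm for 3SUM. That problem tests $X+Y$ against $n$ given numbers, whereas our algorithm locates the sums among $n^2/\operatorname{polylog}n$ splitters. We do not use their techniques.

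\section{Conclusion}\label{sec:conclusion}
The pairwise sums of two real lists can be sorted asymptotically faster than arbitrary reals. Every part of Algorithm~\ref{alg:main} other than the packed search takes $O(n^2\log\log n)$ expected time. A faster way to locate the sums among the cells of Section~\ref{sec:integer} would therefore improve \eqref{eq:main} directly, down to that bound.

The algorithm is randomized, relies on table lookups in logarithmic words, and has a very large size threshold. We leave open whether $X+Y$ can be sorted in $O(n^2)$ time, and whether $o(n^2\log n)$ time can be achieved deterministically.

\appendix
\section{Arithmetic for the preparation}\label{app:arith}
We use two standard facts. First, multiplication, division and Chinese remaindering on $b$-bit integers take $b\operatorname{polylog}b$ time~\cite{GG}. Second, the determinant of an $m\times m$ matrix over a field, and its inverse when it exists, take $O(m^{2.81})$ field operations~\cite{Strassen,BH}. Throughout this appendix, $m=O(\kappa^6\sqrt n)$.

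\subsection{Finding the kept steps}\label{app:basis}
Choose a uniform prime $P_0\in[n^{10},2n^{10}]$. The exact vectors $F_1,\ldots,F_\nu$ have a nonzero $\nu\times\nu$ minor of absolute value at most $(16n)^m$. With probability $1-O(1/n)$, the prime does not divide it. In that case these vectors are independent modulo $P_0$. Reduction modulo a prime cannot increase rank, so every step in the rational span of $F_1,\ldots,F_i$ also lies in their span modulo $P_0$.

During the scan, maintain the reduced echelon form of the kept steps modulo $P_0$. Maintain also a uniform vector $\eta$ orthogonal to them modulo $P_0$, and the residues $\langle\ell_p,\eta\rangle$ for all entries. Keep a step exactly when its inner product with $\eta$ is nonzero, which is tested in constant time. A dependent step is always rejected. The next independent step is missed with probability $1/P_0$.

After keeping a step, write it out in $O(n)$ time, update the echelon form and draw a new $\eta$ in $\Ot(m^2)$ time, and recompute the residues along the forest in $O(n)$ time. Including the sorting, the total is $O(K\log n)+\Ot(m^3+mn)=O(N)$. The unit vectors of the nonpivot columns complete the kept steps to a matrix that is nonsingular modulo $P_0$, and hence over the rationals.

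\subsection{Proof of Lemma~\ref{lem:round}}\label{app:round}
Map zeros to zero, and restore signs at the end. After sorting, we may assume $0<u_1\leq\cdots\leq u_t$. Put $\omega\coloneqq\lceil2\log W\rceil+3$ and define
\[
 \alpha_1\coloneqq1,\qquad\alpha_{i+1}\coloneqq\alpha_i\min\{u_{i+1}/u_i,\,2^\omega\}.
\]
For $j\leq i$, the ratios $\alpha_j/\alpha_i$ and $u_j/u_i$ are either equal or both at most $2^{-\omega}$.

Binary long division finds each factor $\min\{u_{i+1}/u_i,2^\omega\}$ to $3\omega$ fractional bits with $O(\omega)$ real doublings, subtractions and comparisons. Multiply the factors successively, keeping $3\omega$ significant bits. Since $t<W$, this gives numbers $\hat u_i$ with $|\hat u_i-\alpha_i|\leq2^{-\omega}\alpha_i$, in $\Ot(t\omega)$ time. Let $\tilde u_i$ be these numbers multiplied by $2^{4\omega}$, which makes them integers.

Let $c\neq0$ satisfy \eqref{eq:nocancel}, and let $i$ be the largest index with $c_i\neq0$. For $j\leq i$ we have $|\hat u_j/\alpha_i-u_j/u_i|\leq2^{1-\omega}$. Hence
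\[
 \left|\frac{\langle c,\hat u\rangle}{\alpha_i}-\frac{\langle c,u\rangle}{u_i}\right|
 \leq W2^{1-\omega}<\frac1W\leq\frac{|\langle c,u\rangle|}{u_i},
\]
and the signs agree. If $c$ is supported on zero members of the original list, both inner products vanish.\qed

\subsection{Proof of Lemma~\ref{lem:residue}}\label{app:residue}
\emph{The inverse.} The number $\Delta$ and the entries of $\Delta F^{-1}$ are integers of absolute value at most $H$, so they have $\Ot(m)$ bits. Compute the determinant and adjugate of $F$ modulo $\Ot(m)$ primes of $O(\log n)$ bits, skipping the at most $\log H$ primes that divide the determinant. Chinese remaindering recovers the integers. The time is $\Ot(m^{3.81})=\Ot(n^{1.905})$.

\emph{The residues.} Form the at most $m^2$ products $(\Delta F^{-1})_{ji}\tilde f_i$ and the fewer than $2n$ products $\Delta\tilde\eps_q$. Each is an $\Ot(m)$-bit mantissa times a power of two. Call these numbers, together with $\zeta$, the \emph{terms}. Choose a uniform prime $P\in[n^{10},2n^{10}]$. Compute modulo $P$ every binary prefix of every mantissa, taken without its sign, and of $\zeta$. All of this takes $\Ot(n^{3/2})$ time.

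For a level $i$, the map $\psi_i(x)\coloneqq x/2^{\lambda_i}\bmod P$ is additive from $\mathbb R$ to $\mathbb R/P\mathbb Z$. Its value on a term can be found with error at most $2^{-\tau}=n^{-10}$ in $O(\log n)$ time. If the cut at position $\lambda_i$ lies below the mantissa, use modular exponentiation. Otherwise use the residue of the prefix above the cut, which may be empty, and read the next $\tau$ bits. Negate the result for a negative term.

Adding these values gives $\psi_i$ on the coordinates of $\tilde s$. A pass over the forest then gives $\psi_i(\tilde v_p)$ for all $p$. Add $\psi_i(\zeta)$ at the entries of $Y$, and let $\rho_i(p)$ be the result. Each $\rho_i(p)$ combines at most $4nm+2n+1\leq n^2$ rounded terms, counted with multiplicity, so its error is at most $n^{-8}$. By \eqref{eq:L}, the time for all levels is
\[
 O\bigl((m^2+n)L\log n\bigr)=O(\kappa^{14}N/R)=O(N).
\]

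\emph{Exactness.} For $e=\{a,b\}$, the number $\rho_i(a)+\rho_i(b)$ is within $2n^{-8}$ of $(\tilde v(e)+\zeta)/2^{\lambda_i}$ modulo $P$. Item~1 can fail only if the latter is within $2n^{-8}$ of an integer. If $\lambda_i=\lambda_*$, it lies in $(1/8,5/8)$. Otherwise $\tau\leq\lambda_i\leq\lambda_*-2$, so $\zeta$ is uniform modulo $2^{\lambda_i}$ and the probability is at most $5n^{-8}$. There are at most $n^3$ choices of $e$ and $i$.

Item~2 can fail only if $P$ divides one of the nonzero integers $\cell_i(e)-\cell_i(f)-j$. There are at most $n^5$ of them, each with at most $n^2$ bits, so they have at most $n^7$ prime divisors in total. The prime is drawn from $\Omega(n^{10}/\log n)$ candidates. Both failure probabilities are $O(1/n)$.\qed

\end{document}
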